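\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\pt}{\partial}
\newcommand{\R}{{\mathbb R}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\jb}[1]{\langle #1\rangle}

\numberwithin{equation}{section}

\begin{document}

\title[Mass critical fractional KdV equation]{Modified Energy with Application to\\
Global Well-posedness for the Mass Critical\\ Fractional KdV Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the fractional KdV equation
$\pt_tu-\pt_xD^\alpha u+\pt_x(u^2)=0$ on the line in the mass critical
case $\alpha=1/2$ and in the supercritical range $6/13<\alpha<1/2$.
We show that a solution in $H^m$, $m>3/2$, persists as long as its
energy norm stays bounded. For $\alpha=1/2$ it follows that every such
solution with mass below that of the ground state is global. The same
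holds for the Whitham equation with surface tension. The proof corrects
the frequency localized mass density by cubic and quartic terms, and
uses the corrected density both as a modified energy and in an
interaction Morawetz functional.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper concerns the fractional KdV type equation
\begin{equation}\label{eq}
\left\{
\begin{array}{l}
\pt_tu-\pt_xp(D)u+\pt_x(u^2)=0,\\
u(0,x)=\phi(x),\qquad x\in\R,
\end{array}
\right.
\end{equation}
where $u$ and $\phi$ are real valued. The symbol $p$ of the Fourier
multiplier $p(D)$ is real and even, and satisfies
\begin{equation}\label{hyp}
\big|p(\xi)-|\xi|^\alpha\big|\le C\jb{\xi}^{-1},
\qquad \jb{\xi}=\sqrt{1+\xi^2}.
\end{equation}
The basic example is $p(D)=D^\alpha$, with symbol $|\xi|^\alpha$. It
gives the KdV equation for $\alpha=2$ and the Benjamin--Ono equation
for $\alpha=1$. The value $\alpha=1/2$ occurs in water waves. The
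Whitham equation with surface tension $\beta>0$ is \eqref{eq} with
\begin{equation}\label{whitham}
p(\xi)=\Big((1+\beta\xi^2)\frac{\tanh\xi}{\xi}\Big)^{1/2},
\end{equation}
and $\beta^{-1/2}p$ satisfies \eqref{hyp} with $\alpha=1/2$. We refer to
Klein-Linares-Pilod-Saut \cite{KLPS} for this model.

The flow conserves the mass $\|u\|_{L^2}^2$ and the energy
\[
E(u)=\frac12\int_\R u\,p(D)u\,dx-\frac13\int_\R u^3\,dx.
\]
For $p(D)=D^\alpha$ the equation is mass critical when $\alpha=1/2$ and
energy critical when $\alpha=1/3$. For $\alpha>1/3$ it has the solitary
wave $Q(x-t)$, where $Q$ is the ground state of $D^\alpha Q+Q=Q^2$; see
Weinstein \cite{W} and Frank-Lenzmann \cite{FL}. If $\alpha=1/2$ and
$\|\phi\|_{L^2}<\|Q\|_{L^2}$, the conservation laws bound the solution in
the energy space $H^{1/4}$. The question is whether such solutions
stay smooth. The computations of Klein-Saut \cite{KS} led them to
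conjecture that small solutions are global, and that for $\alpha=1/2$
solutions with negative energy and mass above that of $Q$ blow up.

The known local theory does not reach the energy space at
$\alpha=1/2$. Well-posedness in $H^m$ for $m>3/2$ is classical
\cite{ABFS}. For $0<\alpha<1$, Linares-Pilod-Saut \cite{LPS} lowered
the exponent to $m>3/2-3\alpha/8$. Molinet-Pilod-Vento \cite{MPV1}
reached $m>3/2-5\alpha/4$, which gives global well-posedness for
$\alpha>6/7$. In \cite{MPV2} they obtained global well-posedness for
$\alpha>2/3$, and in the energy space for $\alpha>4/5$. For data of
small size $\epsilon$, Ehrnstr\"om-Wang \cite{EW} proved a lifespan of
order $\epsilon^{-2}$. To our knowledge, global regularity has not
been established for any $\alpha\le1/2$, even for small data in $H^m$.

We prove the following continuation criterion.

\begin{theorem}\label{main}
Let $6/13<\alpha\le1/2$ and $m>3/2$, and assume \eqref{hyp}. Let
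$u\in C([0,T^*);H^m(\R))$ be the maximal solution of \eqref{eq} with
$\phi\in H^m(\R)$. If $T^*<\infty$, then
\[
\sup_{0\le t<T^*}\|u(t)\|_{H^{\alpha/2}}=\infty.
\]
\end{theorem}

The obstacle is the derivative in the nonlinear term. The standard
energy method needs a bound for $\pt_xu$ in $L^1_tL^\infty_x$, which is
far beyond the energy norm. To measure the gap, rescale the frequency
$N$ to $1$. The corresponding part $v_N$ of a solution of bounded energy
norm then has size $\epsilon=N^{(1-3\alpha)/2}$, and unit time becomes
$N^{1+\alpha}$. This time is $\epsilon^{-6}$ when $\alpha=1/2$, and it is
longer when $\alpha<1/2$.

Our starting point is the modified energy which Segata \cite{S},
following Kwon \cite{Kwon}, used for a fourth order Schr\"odinger type
equation on the torus. One adds lower order terms to the energy, chosen
so that their derivative along the linear flow cancels the worst terms
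in the energy identity. No smoothing estimate for the linear group is
needed. We apply this idea to the density $\rho_2=|v_N|^2$ and construct
cubic and quartic corrections such that
\[
\pt_t(\rho_2+\rho_3+\rho_4)=\pt_xF+\text{remainder}.
\]
The term $\rho_3$ removes all cubic interactions, and $\rho_4$ removes
the generation of third harmonics. The quartic terms which remain
are controlled by two bilinear factors $\pt_x(v_N\overline{v}_M)$, and
the quintic terms by one. We estimate these factors in $L^2_{t,x}$ by
inserting the same corrected densities into an interaction Morawetz
functional. The estimate loses a small power of the \emph{lower}
frequency $M$, and the energy estimate can absorb this loss. Thus a
uniform bound in a Sobolev norm improves itself by a fixed amount, and
finitely many steps lead from $H^{\alpha/2}$ to a Lipschitz bound.

Several other tools come from earlier work. Corrections defined in
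Fourier variables go back to \cite{CKSTT}, and cubic ones were used
for \eqref{eq} in \cite{MPV1,MPV2}. One dimensional interaction Morawetz
identities are due to Planchon-Vega \cite{PV} and
Colliander-Grillakis-Tzirakis \cite{CGT}. Their use with corrected
densities and fluxes, a fine frequency decomposition, and bilinear norms
that are uniform under translations is due to Ifrim-Tataru
\cite{IT1,IT2,IT3,IT4}. They treat small solutions of equations with
cubic nonlinearities, including general dispersion relations. Here the
nonlinearity is quadratic, the solution is large, and only its energy
norm is known to be bounded.

Together with the conservation laws, Theorem \ref{main} gives global
well-posedness below the ground state.

\begin{theorem}\label{global}
Let $m>3/2$ and $\phi\in H^m(\R)$. In each of the following cases
\eqref{eq} has a unique solution $u\in C(\R;H^m(\R))$. On bounded time
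intervals it depends continuously on $\phi$.

{\rm (i)} The condition \eqref{hyp} holds with $\alpha=1/2$, and
$\|\phi\|_{L^2}<\|Q\|_{L^2}$.

{\rm (ii)} The symbol is \eqref{whitham}, and
$\|\phi\|_{L^2}<\sqrt\beta\,\|Q\|_{L^2}$, where $Q$ is the ground state
for $\alpha=1/2$.

{\rm (iii)} $p(D)=D^\alpha$ with $6/13<\alpha<1/2$, and, with
$\nu=(3\alpha-1)/(1-2\alpha)$,
\[
E(\phi)\|\phi\|_{L^2}^{2\nu}<E(Q)\|Q\|_{L^2}^{2\nu},\qquad
\|D^{\alpha/2}\phi\|_{L^2}\|\phi\|_{L^2}^{\nu}
<\|D^{\alpha/2}Q\|_{L^2}\|Q\|_{L^2}^{\nu}.
\]
\end{theorem}

No spatial decay and no smallness of the $H^m$ norm is assumed. The
exponent $6/13$ comes from the method, and the range
$1/3<\alpha\le6/13$ remains open. We do not prove blow-up above the
ground state, nor well-posedness in the energy space itself.

Section \ref{sec:prelim} recalls the local theory and sets up the
frequency decomposition. The modified energy is constructed in Section
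\ref{sec:energy}. Section \ref{sec:proof} contains the bilinear
estimate and the proofs of the two theorems.

\section{Local Solutions and Frequency Decomposition}\label{sec:prelim}

The operator $\pt_xp(D)$ is skew-adjoint and commutes with derivatives.
Hence the classical energy method applies to \eqref{eq} and gives the
following well known result; see \cite{ABFS,LPS}.

\begin{lemma}\label{local}
Let $m>3/2$ and $\phi\in H^m$. Then \eqref{eq} has a unique maximal
solution $u\in C([0,T^*);H^m)$, and mass and energy are conserved. If
$T^*<\infty$, then $\int_0^{T^*}\|\pt_xu\|_{L^\infty}dt=\infty$. In
particular higher regularity persists on $[0,T^*)$. For $T<T^*$ the
solution map is defined and continuous from a neighborhood of $\phi$ in
$H^m$ to $C([0,T];H^m)$.
\end{lemma}

From now on we put
\[
\delta=\alpha-\frac6{13}\in\Big(0,\frac1{26}\Big],\qquad
\omega(\xi)=\xi\jb{\xi}^\alpha,\qquad r(\xi)=\xi p(\xi)-\omega(\xi).
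\]
By \eqref{hyp}, $r$ is odd and bounded. The function $\omega$ is smooth,
odd, and strictly convex on $[0,\infty)$, and
$\omega''(\xi)\sim\xi^{\alpha-1}$ for $\xi\ge1$. We also use the even
symmetric function
\begin{equation}\label{g}
g(\xi_1,\xi_2)=\frac{\omega(\xi_1)+\omega(\xi_2)}{\xi_1+\xi_2}
=\int_0^1\omega'\big(t\xi_1-(1-t)\xi_2\big)\,dt.
\end{equation}

Fix $\kappa=10^{-3}$ and $\lambda=1+\kappa/10$. The frequencies
$N,M,L,\dots$ range over $1,\lambda,\lambda^2,\dots$. Two frequencies are
\emph{separated} if the larger is at least $\lambda^3$ times the smaller.
Let $\varphi_1$ be a smooth even function, equal to $1$ on $[-1,1]$ and
supported in $[-\lambda,\lambda]$. For $N>1$ let
\[
\varphi_N(\xi)=\{\varphi_1(\xi/N)-\varphi_1(\lambda\xi/N)\}1_{\xi>0},
\]
which is supported in $[N/\lambda,\lambda N]$. With $v_N=\varphi_N(D)u$
we have $u=v_1+\sum_{N>1}(v_N+\overline v_N)$. We write
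$w^h(x)=w(x+h)$.

Until the end of Subsection \ref{sec:bilinear}, $u\in C([0,T];H^\infty)$
is a solution of \eqref{eq} such that, for some $s\ge\alpha/2$ and $B>0$,
\begin{equation}\label{Hs}
\sup_{0\le t\le T}\|v_N(t)\|_{L^2}\le Bc_N\quad\text{for all }N,
\qquad c_N=N^{-s}.
\end{equation}
Implicit constants depend only on $p$, $\alpha$, $s$, $B$ and an upper
bound for $T$. Space-time norms are taken over $[0,T]\times\R$. Put
\[
d_N=N^{2/13}c_N,\qquad l_N=N^{8/39}c_N.
\]
The sequences $c_N,d_N,l_N$ are negative powers of $N$, and
\begin{equation}\label{d}
d_N\le N^{-1/13-\delta/2}.
\end{equation}
Let $X$ be the least number $\ge1$ such that
\begin{equation}\label{X}
\|\pt_x(v_N^h\overline v_M)\|_{L^2_{t,x}}\le XN^{1-\alpha/2}c_Nd_M
\qquad(M\le N,\ h\in\R).
\end{equation}
It is finite because $u$ is smooth. We shall see that $X\lesssim1$.

\begin{lemma}\label{basic}
We have
\begin{gather}
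N^{-\alpha}\log^2(2N)\sum_{L\le N}\|v_L\|_{L^\infty_{t,x}}
\lesssim N^{-1/6},\label{Linf}\\
\|v_N^hv_M\|_{L^2_{t,x}}\lesssim XN^{-\alpha/2}c_Nd_M
\qquad(N\ge\lambda^3M),\label{L2}\\
\|v_N\|_{L^6_{t,x}}\lesssim X^{2/9}l_N.\label{L6}
\end{gather}
\end{lemma}

\begin{proof}
Bernstein's inequality gives
$\|v_L\|_{L^\infty}\lesssim L^{1/2}c_L\le L^{(1-\alpha)/2}$. Since
$(3\alpha-1)/2>5/26>1/6$, \eqref{Linf} follows. If $N\ge\lambda^3M$, the
spectrum of $v_N^h\overline v_M$ lies in $\xi\gtrsim N$, so \eqref{X}
implies \eqref{L2}. Finally, $w=|v_N|^2$ satisfies
$\|w\|_{L^\infty}^{3/2}\lesssim\|w\|_{L^1}^{1/2}\|\pt_xw\|_{L^2}$. Hence
$\int w^3dx\lesssim\|w\|_{L^1}^{5/3}\|\pt_xw\|_{L^2}^{4/3}$. By
\eqref{X}, $\|\pt_xw\|_{L^2_{t,x}}\le XN^{12/13}c_N^2$, and H\"older's
inequality in time gives \eqref{L6}.
\end{proof}

We next introduce multilinear densities. Normalize the Fourier transform
by $u=\int e^{ix\xi}\hat u\,d\xi$, and for a symbol $\tau$ on $\R^n$ set
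\[
\Pi_n[\tau](x)=\int_{\R^n}e^{ix\zeta}\tau(\xi)\prod_{j=1}^n\hat u(\xi_j)\,d\xi,
\qquad\zeta=\xi_1+\dots+\xi_n.
\]
Thus $\Pi_n[i\zeta\tau]=\pt_x\Pi_n[\tau]$. Let
$\Omega_n=\sum\omega(\xi_j)$ and $r_n=\sum r(\xi_j)$. For symmetric
$\tau$ the equation gives
\begin{equation}\label{dt}
\begin{split}
\pt_t\Pi_n[\tau]&=\Pi_n[i(\Omega_n+r_n)\tau]\\
&\quad-in\,\Pi_{n+1}\big[(\xi_n+\xi_{n+1})
\tau(\xi_1,\dots,\xi_{n-1},\xi_n+\xi_{n+1})\big].
\end{split}
\end{equation}

We write $\tau=\OO(A)$ on a set if $\tau(\xi)=\int e^{ih\cdot\xi}d\mu(h)$
there, for a complex measure $\mu$ of total variation $\lesssim A$. This
notation is compatible with sums, products, averages over a parameter,
and linear substitutions. By Fourier series, $\tau=\OO(A)$ on a box with
sides $\lesssim L_j$ provided that
$|\pt^\gamma\tau|\lesssim A\prod L_j^{-\gamma_j}$ on the box enlarged by
a fixed small multiple of $L_j$ in each direction.

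The cutoffs $\prod_j\varphi_{N_j}(\pm\xi_j)$, with no choice of sign when
$N_j=1$, form a partition of unity on $\R^n$. Their supports lie in boxes
which we call \emph{blocks}. If $\tau=\OO(A)$ on a block, the contribution
of this block to $\Pi_n[\tau]$ has the form $A\,[N_1,\dots,N_n]$. Here
$[N_1,\dots,N_n]$ stands for any function
\[
\int\prod_{j=1}^nw_j(t,x+h_j)\,d\mu(h),\qquad
w_j\in\{v_{N_j},\overline v_{N_j}\},\quad\|\mu\|\lesssim1,
\]
with $\mu$ independent of $t$. All the above bounds are uniform under
translations. By Minkowski's inequality such a function can therefore be
estimated like the product $v_{N_1}\cdots v_{N_n}$. Unless stated
otherwise we order the frequencies so that $N_1\ge\dots\ge N_n$.

\section{Modified Energy}\label{sec:energy}

Let $N$ be larger than a suitable constant $N_*$. Let $b(\xi_1,\xi_2)$ be
a smooth symmetric symbol with
$|\pt^\gamma b|\lesssim N^{-|\gamma|}$, supported where
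\[
\xi_1\xi_2<0,\qquad N/\lambda\le|\xi_1|,|\xi_2|\le\lambda N.
\]
The construction below is linear in $b$ and uses finitely many of these
derivative bounds. We put
\[
\rho_2=\Pi_2[b],\qquad F_2=\Pi_2[gb],\qquad R_2=\Pi_2[ir_2b].
\]
Since $r$ is odd and bounded,
\begin{equation}\label{R2}
\int_\R R_2\,dx=0,\qquad\|R_2\|_{L^\infty_tL^1_x}\lesssim c_N^2.
\end{equation}

\begin{lemma}\label{density}
There are $\rho_3=\Pi_3[\sigma]$, $F_3=\Pi_3[f]$, quartic densities
$\rho_4$, $F_4$, and a remainder $R$ such that
\begin{equation}\label{law}
\pt_t(\rho_2+\rho_3+\rho_4)=\pt_x(F_2+F_3+F_4)+R_2+R,
\end{equation}
with the following properties.

{\rm (i)} $\|\rho_3\|_{L^\infty_tL^1_x}+\|\rho_4\|_{L^\infty_tL^1_x}
\lesssim N^{-\delta}c_N^2$ and
$\|R\|_{L^1_{t,x}}\lesssim X^2N^{-\delta}c_N^2$.

{\rm (ii)} For $n=2,3,4$, the functions $\rho_n$ and $F_n$ are sums over
blocks with $N_1\gtrsim N$ and $N_2\ge N_1/4$ of terms
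\[
N_1^{-(n-2)\alpha}[N_1,\dots,N_n]\quad\text{and}\quad
N_1^{\alpha-(n-2)\alpha}[N_1,\dots,N_n],
\]
respectively. A factor $\log^2N_1$ is allowed when $n=4$. If $n\le3$,
one of the $N_j$ is within a factor $\lambda^2$ of $N$. If $n\ge3$, then
either $N_1$ and $N_3$ are separated, or $n=4$ and $N_4\sim N_1$.

{\rm (iii)} On blocks with $N_3\le N/100$,
\[
f=g(\xi_1,\xi_2)\sigma+\Theta\,b(\xi_1,\xi_2),
\]
where $\Theta=\OO(1)$ does not depend on $b$.
\end{lemma}

\begin{proof}
\emph{Step 1. The cubic correction.}
By \eqref{dt},
\[
\pt_t\rho_2=\pt_xF_2+R_2-\frac{2i}3\Pi_3[a],\qquad
a=\sum_{j=1}^3(\zeta-\xi_j)\,b(\zeta-\xi_j,\xi_j).
\]
On the support of $a$ we have $|\zeta|\le\kappa N/2$ and
$|\xi|\ge N/\lambda$. Let $\chi$ be smooth, equal to $1$ on
$[-\kappa/2,\kappa/2]$, and supported in $[-\kappa,\kappa]$. Let
$\vartheta_j$ be the sum of the cutoffs of those blocks whose $j$-th
frequency is the smallest, ties being shared equally. Put
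\[
\Theta_j=-\frac23\,\vartheta_j(\xi)\,
\chi\Big(\frac{\zeta}{10|\xi|}\Big)\chi\Big(\frac zN\Big).
\]
Here $z$ is a parameter, which is set equal to the total frequency
$\zeta$ whenever we form a density. Then $-\frac23a=\sum_j\Theta_ja$.

Consider the support of $\Theta_3$, with $|\xi|\gtrsim N$. There
$|\zeta|\le|\xi|/100$ and $|\xi_3|\le\lambda^2\mu$, where
$\mu=\min(|\xi_1|,|\xi_2|)$. Hence $\xi_1\xi_2<0$ and $\mu\sim|\xi|$. By
\eqref{g} and convexity, for $N_*$ large,
\begin{equation}\label{denom}
g(\xi_1,\xi_2)-\jb{\xi_3}^\alpha
\ge\omega'(\mu)-\jb{\lambda^2\mu}^\alpha\gtrsim|\xi|^\alpha.
\end{equation}
Define
\[
e=\frac{(\xi_1+\xi_3)b(\xi_1+\xi_3,\xi_2)+(\xi_2+\xi_3)b(\xi_1,\xi_2+\xi_3)
-\zeta b(\xi_1,\xi_2)}{\xi_3}.
\]
The numerator vanishes at $\xi_3=0$. Thus $e$ is smooth, and
$|\pt^\gamma e|\lesssim N^{-|\gamma|}$ for $|\xi|\lesssim N$. Moreover
$\Theta_3e$ is supported in $|\xi|\sim N$. We have the identities
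\begin{align*}
a&=\zeta\{b(\xi_1,\xi_2)+b(\zeta-\xi_3,\xi_3)\}
+\xi_3\{e-b(\zeta-\xi_3,\xi_3)\},\\
\Omega_3&=\zeta g(\xi_1,\xi_2)-\xi_3\{g(\xi_1,\xi_2)-\jb{\xi_3}^\alpha\}.
\end{align*}
Accordingly we set
\begin{align*}
\sigma_3&=\Theta_3\,\frac{e-b(z-\xi_3,\xi_3)}{g(\xi_1,\xi_2)-\jb{\xi_3}^\alpha},\\
f_3&=\Theta_3\{b(\xi_1,\xi_2)+b(z-\xi_3,\xi_3)\}+g(\xi_1,\xi_2)\sigma_3.
\end{align*}
Define $\sigma_1,\sigma_2,f_1,f_2$ by permuting the variables, and let
$\sigma=\sum\sigma_j$, $f=\sum f_j$. These symbols are symmetric, and
for $z=\zeta$
\begin{equation}\label{division}
-\tfrac23a=\zeta f-\Omega_3\sigma.
\end{equation}
By \eqref{denom},
\begin{equation}\label{sigma}
|\xi|^\alpha|\pt_\xi^\gamma\pt_z^k\sigma|+|\pt_\xi^\gamma\pt_z^kf|
\lesssim N^{-k}\prod_{j=1}^3\jb{\xi_j}^{-\gamma_j}.
\end{equation}
On the supports of $\sigma$ and $f$ we have $|z|\le\kappa N$ and
$|\zeta|\le|\xi|/100$, and one of the $|\xi_j|$ lies in
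$[N/\lambda,\lambda N]$. Three numbers of nearly equal modulus cannot have
such a small sum, so $N_1$ and $N_3$ are separated. This proves (ii) for
$n\le3$. Property (iii) follows from the formula for $f_3$.

On the plane $\zeta=z=0$, both $a$ and $\Omega_3$ are odd, and
$\Omega_3\ne0$ on a dense set. Hence \eqref{division} shows that
\begin{equation}\label{Sigma}
\Sigma(\xi,\xi')=\sigma(\xi,\xi',-\xi-\xi')\big|_{z=0}
\quad\text{is symmetric and even.}
\end{equation}

\emph{Step 2. The quartic symbol.}
By \eqref{dt} and \eqref{division},
\[
\pt_t(\rho_2+\rho_3)=\pt_x(F_2+F_3)+R_2+\Pi_3[ir_3\sigma]-\frac i2\Pi_4[\tau],
\]
where, with $\{i,j,k,l\}=\{1,2,3,4\}$,
\[
\tau=\sum_{k<l}S(\xi_i,\xi_j,\xi_k+\xi_l),\qquad
S(\xi,\xi',\eta)=\eta\,\sigma(\xi,\xi',\eta).
\]
Splitting a variable does not change the total frequency, so the
parameter $z$ again equals $\zeta$ in all six terms.

Consider a block which meets the support of $\tau$. Then $N_1\ge N/3$,
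and $|\zeta|\le\kappa N$ at some point of the block. Hence
$N_2\ge N_1/4$. Decompose $\eta=\xi_k+\xi_l$ into pieces with
$\jb\eta\sim L$. By \eqref{sigma}, the corresponding piece of $S$ is
$\OO(L^{1-\alpha})$. It vanishes unless $L\lesssim\max(N_k,N_l)$ and
$L\lesssim\max(N_i,N_j)$. Summing in $L$, we obtain
\begin{equation}\label{crude}
\tau=\OO(N_1^{1-\alpha}),
\end{equation}
and the two terms with $(k,l)=(1,2)$ and $(3,4)$ are
$\OO(N_3^{1-\alpha})$.

We distinguish three types of blocks. In type A, the frequencies
$N_1,N_3$ are separated, and so are $N_2,N_4$. If this fails, three of the
$N_j$ lie in $[K,\lambda^2K]$ for some $K\ge N_1/5$. Since $\zeta$ is
small, only two possibilities remain, up to a permutation and an
overall sign:
\[
\text{type B: }\ \xi\approx K(1,1,1,-3),\qquad
\text{type C: }\ \xi\approx K(1,-1,1,-1).
\]
Here each coordinate differs from the indicated value by at most
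$0.03K$.

\emph{Step 3. Blocks of type A.}
We claim that
\begin{equation}\label{A}
\tau=\zeta\,\OO(N_1^{-\alpha})+\OO(N_3^{1-\alpha}).
\end{equation}
If $N_3>N_1/100$, this follows from \eqref{crude}. Otherwise let
$\{j,j'\}=\{3,4\}$. By \eqref{sigma} and Taylor's formula in the last
argument of $S$, with $z$ fixed,
\begin{align*}
&S(\xi_2,\xi_{j'},\xi_1+\xi_j)+S(\xi_1,\xi_{j'},\xi_2+\xi_j)\\
&\qquad=(\xi_1+\xi_2)\,\sigma(\xi_1,\xi_2,\xi_{j'})+\xi_j\,\OO(N_1^{-\alpha}).
\end{align*}
Since $\xi_1+\xi_2=\zeta-\xi_3-\xi_4$ and
$N_3N_1^{-\alpha}\le N_3^{1-\alpha}$, the claim follows.

We put the first term of \eqref{A} into $F_4$ and the second into $R$.
Applying \eqref{L2} to both separated pairs bounds the $L^1_{t,x}$ norm
of the second by
\[
X^2N_3^{1-\alpha}N_1^{-\alpha}c_{N_1}^2d_{N_3}d_{N_4}.
\]
By \eqref{d}, $\sum d_{N_4}\lesssim1$ and
$N_3^{1-\alpha}d_{N_3}\le N_3^{6/13}$. The sum over all blocks of type A
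is therefore $\lesssim X^2N^{-\delta}c_N^2$.

\emph{Step 4. Blocks of type B.}
All arguments of $\sigma$ now have size $K$, so $K\sim N$. There are
boundedly many such blocks, and $|\Omega_4|\gtrsim N^{1+\alpha}$ on them.
Let $\tau_B$ be the product of $\tau$ and the sum of their cutoffs, and set
\[
\rho_4=\frac12\Pi_4[\tau_B/\Omega_4].
\]
By \eqref{crude}, $\rho_4$ is a sum of terms
$N^{-2\alpha}[N_1,\dots,N_4]$. Its derivative along the linear flow
generated by $\omega$ cancels $-\frac i2\Pi_4[\tau_B]$.

In the nonlinear part of $\pt_t\rho_4$, one of the four factors is
replaced by a projection of $\pt_x(u^2)$. This gives quintic terms with
coefficient $N^{1-2\alpha}$. They contain three of the old factors and two
new factors, of frequencies $L\ge L'$ with $L\gtrsim N$. We select a
separated pair as follows. If $L'\le K/2$, pair $L'$ with an old frequency
near $K$. If $L'>K/2$ and the factor near $3K$ is still present, pair it
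with an old frequency near $K$. If $L'>K/2$ and that factor was replaced,
then $L\ge1.4K$, and we pair $L$ with an old frequency near $K$.

In each case the other three frequencies are $\gtrsim N$. We apply
\eqref{L2} to the pair and \eqref{L6} to the other factors. The sums in
$L,L'$ are geometric, and the $L^1_{t,x}$ norm is at most a constant times
\[
X^{5/3}N^{1-2\alpha}N^{-\alpha/2}c_Nl_N^3
\le X^{5/3}N^{21/13-7\alpha/2}c_N^2=X^{5/3}N^{-7\delta/2}c_N^2.
\]
We put these terms into $R$.

\emph{Step 5. Blocks of type C.}
Label the variables so that $\xi_1,\xi_3>0>\xi_2,\xi_4$, and put
$y=\xi_1+\xi_2$ and $y'=\xi_1+\xi_4$. We claim that
\begin{equation}\label{C}
\tau=\zeta\,\OO(K^{-\alpha}\log K)+yy'\,\OO(K^{-1-\alpha}\log K).
\end{equation}
In every term of $\tau$ the first two arguments of $S$ have size $K$.
Thus $|\eta|\lesssim N$ on its support, since some argument has size $N$.
Summing over $\jb\eta\sim L$ and using \eqref{sigma}, we see that
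$\pt_z\tau$ and $\pt_{\xi_3}\tau$ are $\OO(K^{-\alpha}\log K)$. So we may
replace $(\xi_3,z)$ by $(\xi_3-\zeta,0)$, at the cost of the first term in
\eqref{C}. This leaves $y$ and $y'$ unchanged.

It remains to consider $\zeta=z=0$, with coordinates $\xi_1,y,y'$. There
\begin{align*}
\tau&=y\{\Sigma(\xi_3,\xi_4)-\Sigma(\xi_1,\xi_2)\}
+y'\{\Sigma(\xi_2,\xi_3)-\Sigma(\xi_1,\xi_4)\}\\
&\quad+(\xi_1+\xi_3)\{\Sigma(\xi_2,\xi_4)-\Sigma(\xi_1,\xi_3)\}.
\end{align*}
By \eqref{Sigma}, $\Sigma(\xi_3,\xi_4)=\Sigma(\xi_1-y',\xi_2+y')$. Hence
the first term equals
\[
-yy'\int_0^1(\pt_1-\pt_2)\Sigma(\xi_1-ty',\xi_2+ty')\,dt.
\]
The derivative $\pt_1-\pt_2$ does not act on the third argument $-y$ of
$\sigma$. After summation over $\jb y\sim L$, the integral is therefore
$\OO(K^{-1-\alpha}\log K)$. The second term is treated in the same way.
In the third term all arguments of $\sigma$ have size $K$, so its
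derivatives of order $k$ are $\lesssim K^{1-\alpha-k}$. By \eqref{Sigma}
it vanishes when $y=0$ and when $y'=0$. Thus it is
$yy'\OO(K^{-1-\alpha})$, and \eqref{C} is proved.

A decomposition of the $(y,y')$ plane into dyadic annuli shows that
$yy'/(1+y^2+y'^2)=\OO(\log K)$ on the block. Moreover
\[
y^2=\zeta y-(\xi_1+\xi_2)(\xi_3+\xi_4),\qquad
y'^2=\zeta y'-(\xi_1+\xi_4)(\xi_2+\xi_3).
\]
Consequently $\tau$ is the sum of $\zeta\,\OO(K^{-\alpha}\log^2K)$, which
we put into $F_4$, and of
\[
\{1-(\xi_1+\xi_2)(\xi_3+\xi_4)-(\xi_1+\xi_4)(\xi_2+\xi_3)\}\,
\OO(K^{-1-\alpha}\log^2K),
\]
which we put into $R$. Each of the two products in the braces yields two
factors of the form estimated in \eqref{X}. For the constant term we use
$\|v_{N_j}\|_{L^4}^4\lesssim Kc_K^4$. By \eqref{d}, the $L^1_{t,x}$ norm is
\[
\lesssim X^2K^{1-2\alpha}(\log^2K)\,c_K^2d_K^2
\le X^2K^{-1/13}(\log^2K)\,c_K^2.
\]
The sum over $K\gtrsim N$ is $\lesssim X^2N^{-\delta}c_N^2$.

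\emph{Step 6. Conclusion.}
Steps 3--5 give (ii) for $n=4$. To bound $\rho_3$ and $\rho_4$ in $L^1_x$,
put the two highest factors in $L^2$ and use \eqref{Linf} for the others.
This gives $N^{-1/6}c_N^2$. The terms containing $r_3$ and $r_4$ obey the
same bound, since $r(D)v_L$ satisfies the same $L^2$ and Bernstein
estimates as $v_L$. We put them into $R$. This proves \eqref{law} and (i).
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{global}}\label{sec:proof}

We proceed in three stages:

\vskip2mm
(i) a bound for the constant $X$ in \eqref{X},

(ii) the gain of regularity, which gives Theorem \ref{main},

(iii) the bound for the energy norm below the ground state.

\subsection{Bilinear estimate}\label{sec:bilinear}

\begin{lemma}\label{bilinear}
Under the assumption \eqref{Hs}, we have $X\lesssim1$.
\end{lemma}

\begin{proof}
Let $N_0\ge\max(N_*,10^4)$ be chosen later. Constants in this proof are
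independent of $N_0$, except those written $C(N_0)$. We shall show that
for all $M\le N$ and $h\in\R$,
\begin{equation}\label{goal}
\|\pt_x(v_N^h\overline v_M)\|_{L^2_{t,x}}^2
\le\{C(N_0)+CN_0^{-\delta}X^2\}N^{2-\alpha}c_N^2d_M^2.
\end{equation}
This implies $X^2\le C(N_0)+CN_0^{-\delta}X^2$. Since $X$ is finite, the
lemma then follows by taking $N_0$ large. For $N<N_0$, \eqref{goal} is a
consequence of Bernstein's inequality. So let $N\ge N_0$.

\emph{Step 1. Choice of the densities.}
Consider the box
\[
\xi_1,-\xi_2\in\operatorname{supp}\varphi_N,\qquad
\eta_1,-\eta_2\in\operatorname{supp}\varphi_M,
\]
and write $g(\xi)=g(\xi_1,\xi_2)$, $g(\eta)=g(\eta_1,\eta_2)$. If $N$ and
$M$ are separated, then $g(\xi)-g(\eta)\gtrsim N^\alpha$ by \eqref{g}, and
we put $k=(\xi_1+\eta_2)/(g(\xi)-g(\eta))$. Otherwise we define $k$ by
\[
\frac1k=\int_0^1\!\!\int_0^1
\omega''\big(t\xi_1-(1-t)\xi_2-t'(\xi_1+\eta_2)\big)\,dt\,dt'
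\sim N^{\alpha-1}.
\]
In both cases
$|\pt_\xi^\gamma\pt_\eta^{\gamma'}k|\lesssim N^{1-\alpha-|\gamma|}M^{-|\gamma'|}$
on a slightly larger box. By \eqref{g},
\begin{equation}\label{k}
k\{g(\xi)-g(\eta)\}=\xi_1+\eta_2
\quad\text{when }\xi_1+\xi_2+\eta_1+\eta_2=0.
\end{equation}
A Fourier series expansion of $(\xi_1+\eta_2)k$ gives
\begin{equation}\label{series}
(\xi_1+\eta_2)k\,\varphi_N(\xi_1)\varphi_N(-\xi_2)
\varphi_M(\eta_1)\varphi_M(-\eta_2)
=N^{2-\alpha}\sum_{j\in\mathbb Z^4}\gamma_jb_j(\xi)\tilde b_j(\eta).
\end{equation}
Here $\gamma_j$ decreases rapidly, and $b_j$, $\tilde b_j$ are the
corresponding products of cutoffs multiplied by exponentials. After
symmetrization they satisfy the assumptions of Section \ref{sec:energy} at
frequencies $N$ and $M$, provided $M\ge N_0$ in the case of
$\tilde b_j$. The constants grow polynomially in $|j|$. This growth is
absorbed by $\gamma_j$, and we omit $j$ from the densities.

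Let $\rho_n,F_n$ be the densities associated with $b_j$, and let
$\tilde\rho_n,\tilde F_n$ be those associated with $\tilde b_j$. If
$M<N_0$ we use only $\tilde\rho_2=[M,M]$ and $\tilde F_2=M^\alpha[M,M]$,
and set the higher terms equal to zero. On the hyperplane in \eqref{k}
we have $-(\xi_1+\eta_2)(\xi_2+\eta_1)=(\xi_1+\eta_2)^2$. Therefore
\eqref{k} and \eqref{series} yield
\begin{equation}\label{mainterm}
\|\pt_x(v_N^h\overline v_M)\|_{L^2_x}^2
=N^{2-\alpha}\sum_j\gamma_j\int_\R(F_2^h\tilde\rho_2-\rho_2^h\tilde F_2)\,dx.
\end{equation}

\emph{Step 2. The interaction functional.}
Let $\rho=\sum\rho_n$, $F=\sum F_n$ and $G=\pt_t\rho-\pt_xF$. Define
$\tilde\rho,\tilde F,\tilde G$ likewise. Then
\begin{align*}
\frac d{dt}\iint_{x<x'}\rho^h(x)\tilde\rho(x')\,dx\,dx'
&=\int_\R(F^h\tilde\rho-\rho^h\tilde F)\,dx\\
&\quad+\iint_{x<x'}\{G^h(x)\tilde\rho(x')+\rho^h(x)\tilde G(x')\}\,dx\,dx'.
\end{align*}
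By Lemma \ref{density} and \eqref{R2},
\[
\|\rho\|_{L^\infty_tL^1_x}\lesssim c_N^2,\qquad
\|G\|_{L^1_{t,x}}\lesssim(1+N_0^{-\delta}X^2)c_N^2.
\]
The same bounds, with $c_M$ in place of $c_N$, hold for $\tilde\rho$ and
$\tilde G$ if $M\ge N_0$. If $M<N_0$, the first bound still holds, and
$\|\tilde G\|_{L^1_{t,x}}\le C(N_0)c_M^2$ follows directly from the
equation and Bernstein's inequality. Hence
\begin{equation}\label{morawetz}
\Big|\int_0^T\!\!\int_\R(F^h\tilde\rho-\rho^h\tilde F)\,dx\,dt\Big|
\le\{C(N_0)+CN_0^{-\delta}X^2\}c_N^2c_M^2.
\end{equation}
In view of \eqref{mainterm}, it remains to consider the terms
\begin{equation}\label{errors}
\sum_j\gamma_j\int_0^T\!\!\int_\R
(F_n^h\tilde\rho_{n'}-\rho_n^h\tilde F_{n'})\,dx\,dt,\qquad n+n'\ge5.
\end{equation}
We show that they are $\lesssim N_0^{-\delta}X^2c_N^2d_M^2$.

\emph{Step 3. Quintic terms with one very low frequency.}
Suppose that $M\ge N/100$. We first treat the part of \eqref{errors}
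with $n+n'=5$ in which the cubic factor has lowest frequency
$L\le M/100$. The other four frequencies are then $\sim N$. The cases
$n=3$ and $n'=3$ are symmetric, so let $n=3$ and $\xi_1>0>\xi_2$. By Lemma
\ref{density} (iii), the symbol of
$F_3\tilde\rho_2-\rho_3\tilde F_2$ is
\[
\tfrac12\Theta\,b_j(\xi)\tilde b_j(\eta)
+\{g(\xi)-g(\eta)\}\,\sigma\,\tilde b_j(\eta),
\]
where the factor $\frac12$ comes from symmetrizing $b_j$. After summation
in $j$, the first term is $(\xi_1+\eta_2)\OO(N^{-1})$ by \eqref{series}.
For the second, we use $\sigma=\OO(N^{-\alpha})$ and
$g(\eta)=g(-\eta_2,-\eta_1)$. By Taylor's formula it equals
\[
(\xi_1+\eta_2)\OO(N^{-1})+(\xi_2+\eta_1)\OO(N^{-1}).
\]
Thus every term contains a factor estimated in \eqref{X}. Of the other
three factors, we pair one with $v_L$ and use \eqref{L2}, and we put the
last in $L^\infty$. The resulting bound is
\[
N^{-1}\cdot XN^{1-\alpha/2}c_Nd_N\cdot XN^{-\alpha/2}c_Nd_L\cdot N^{1/2}c_N
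=X^2N^{1/2-\alpha-2/13}c_N^2d_N^2d_L.
\]
Its sum in $L$ is $\lesssim X^2N^{-\delta}c_N^2d_M^2$.

\emph{Step 4. The remaining terms.}
We now take absolute values. By Lemma \ref{density} (ii), each term is a
product
\[
[N_1,\dots,N_n]\,[M_1,\dots,M_{n'}],\qquad N_1\gtrsim N,\quad M_1\gtrsim M.
\]
Put $H=\max(N_1,M_1)$ and $L=\min(N_1,M_1)$, so that $H\gtrsim N$ and
$L\gtrsim M$. The coefficient of the product is at most
\[
H^\alpha N_1^{-(n-2)\alpha}M_1^{-(n'-2)\alpha},
\]
up to the logarithms attached to quartic factors.

Suppose first that $H\ge10L$. Then the pairs $(N_1,M_1)$ and $(N_2,M_2)$
are separated. We apply \eqref{L2} to them and \eqref{Linf} to all other
factors. After summing over the lower frequencies we obtain
\[
X^2c_H^2d_L^2N_1^{-(n-2)/6}M_1^{-(n'-2)/6}\lesssim X^2N_0^{-1/6}c_H^2d_L^2.
\]
Here we used that $n'\ge3$ occurs only for $M\ge N_0$. The sum in $H$ and
$L$ is $\lesssim X^2N_0^{-1/6}c_N^2d_M^2$.

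Next suppose that $H<10L$, and that one of the two factors has its first
and third frequencies separated. Call that third frequency $L'$. We use
\eqref{L2} for this pair, \eqref{L6} for the other three members of
$\{N_1,N_2,M_1,M_2\}$, and \eqref{Linf} for the remaining $n+n'-5$ factors.
The bound is
\begin{equation}\label{near}
\begin{split}
&X^{5/3}H^{-\alpha/2}c_Hd_{L'}l_H^3H^{-(n+n'-5)/6}\\
&\qquad=X^{5/3}H^{1/13-\delta/2-(n+n'-5)/6}c_H^2d_H^2d_{L'}.
\end{split}
\end{equation}
If $n+n'\ge6$, the exponent of $H$ on the right is less than $-\delta$, and
the sum is $\lesssim X^{5/3}N^{-\delta}c_N^2d_M^2$.

If $n+n'=5$, we claim that $L'>M/100$. Otherwise, by Lemma \ref{density}
(ii) and the smallness of the total frequency of the cubic factor, both
$N_1/N$ and $M_1/M$ lie in $[0.9,1.1]$. Then $H<10L$ forces $M\ge N/100$,
and the term was treated in Step 3. This proves the claim, and so
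$\sum d_{L'}\lesssim d_M$. By \eqref{d},
$H^{1/13-\delta/2}d_H\le H^{-\delta}$. Since also $d_H\lesssim d_M$, the
sum of \eqref{near} is again $\lesssim X^{5/3}N^{-\delta}c_N^2d_M^2$.

In the only remaining case, $H<10L$ and one factor is quartic with all
its frequencies $\sim H$. We use \eqref{L6} for these four frequencies and
for the two highest frequencies of the other factor. Any further factors
are estimated by \eqref{Linf}. This gives
\[
X^{4/3}H^{-\alpha}(\log^2H)\,l_H^6
\le X^{4/3}H^{-2\delta}(\log^2H)\,c_H^2d_H^2,
\]
whose sum is $\lesssim X^{4/3}N^{-\delta}c_N^2d_M^2$.

As $X\ge1$, these estimates give the required bound for \eqref{errors}.
With \eqref{mainterm} and \eqref{morawetz}, we obtain \eqref{goal}.
\end{proof}

\subsection{Gain of regularity}

Let $u\in C([0,T];H^\infty)$ be a solution satisfying \eqref{Hs}. For
$N\ge N_*$, apply Lemma \ref{density} to the symmetrization of
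$\varphi_N(\xi_1)\varphi_N(-\xi_2)$, so that $\rho_2=|v_N|^2$. The
modified energy is
\[
E_N(t)=\int_\R(\rho_2+\rho_3+\rho_4)\,dx.
\]
By \eqref{R2} and Lemmas \ref{density} and \ref{bilinear},
\[
\big|E_N(t)-\|v_N(t)\|_{L^2}^2\big|+|E_N(t)-E_N(0)|
\lesssim N^{-\delta}c_N^2.
\]
Therefore
\[
\sup_{0\le t\le T}\|v_N(t)\|_{L^2}^2
\lesssim N^{-2m}\|u(0)\|_{H^m}^2+N^{-2s-\delta}.
\]
Thus \eqref{Hs} holds with $s$ replaced by $\min(s+\delta/2,m)$ and with a
new constant $B$. The gain $\delta/2$ does not depend on $s$.

If $\sup_{[0,T]}\|u(t)\|_{H^{\alpha/2}}\le A$, then \eqref{Hs} holds with
$s=\alpha/2$ and $B\lesssim A$. After finitely many steps it holds with
$s=m$. Bernstein's inequality then gives
\begin{equation}\label{lip}
\sup_{0\le t\le T}\|\pt_xu(t)\|_{L^\infty}\le C\sum_NN^{3/2-m}\le C'.
\end{equation}
Apart from $p$, $\alpha$ and $m$, the constant $C'$ depends only on upper
bounds for $A$, $T$ and $\|u(0)\|_{H^m}$.

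Now let $u$ be as in Theorem \ref{main}. Suppose that $T^*<\infty$ and that
$\|u(t)\|_{H^{\alpha/2}}\le A$ on $[0,T^*)$. Fix $T<T^*$, and choose
$\phi_n\in H^\infty$ converging to $\phi$ in $H^m$. By Lemma \ref{local},
for large $n$ the corresponding solutions $u_n$ belong to
$C([0,T];H^\infty)$ and converge to $u$ in $C([0,T];H^m)$. In particular
they are bounded by $A+1$ in $H^{\alpha/2}$ for large $n$. Applying
\eqref{lip} to $u_n$ and passing to the limit, we bound $\pt_xu$ on
$[0,T]\times\R$ by a constant independent of $T<T^*$. This contradicts
Lemma \ref{local}, and Theorem \ref{main} is proved.

\subsection{Global existence below the ground state}

The equation is invariant under $(t,x)\mapsto(-t,-x)$. By Theorem
\ref{main} and Lemma \ref{local}, it therefore suffices to bound
$\|D^{\alpha/2}u(t)\|_{L^2}$ for $0\le t<T^*$. We use the sharp
Gagliardo--Nirenberg inequality \cite{W,FL}: for $1/3<\alpha<1$,
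\begin{equation}\label{GN}
\int_\R|w|^3dx\le C_\alpha\|D^{\alpha/2}w\|_{L^2}^{1/\alpha}
\|w\|_{L^2}^{3-1/\alpha},
\end{equation}
with equality for $w=Q$. The ground state also satisfies the Pohozaev
identity $\int Q^3dx=3\alpha\|D^{\alpha/2}Q\|_{L^2}^2$.

In case (i), these facts give $C_{1/2}=3/(2\|Q\|_{L^2})$. By \eqref{hyp},
$p(D)-D^{1/2}$ is bounded on $L^2$. The conservation laws then imply
\[
\frac12\Big(1-\frac{\|\phi\|_{L^2}}{\|Q\|_{L^2}}\Big)
\|D^{1/4}u(t)\|_{L^2}^2\le E(\phi)+C\|\phi\|_{L^2}^2,
\]
which is the required bound.

Case (ii) reduces to case (i). Indeed, if
$u(t,x)=\sqrt\beta\,w(\sqrt\beta\,t,x)$, then $w$ solves \eqref{eq} with
the symbol $\beta^{-1/2}p$.

In case (iii), put $Y(w)=\|D^{\alpha/2}w\|_{L^2}\|w\|_{L^2}^\nu$ and
$\Phi(Y)=Y^2/2-C_\alpha Y^{1/\alpha}/3$. By \eqref{GN},
\[
\Phi(Y(u(t)))\le E(\phi)\|\phi\|_{L^2}^{2\nu}
<E(Q)\|Q\|_{L^2}^{2\nu}=\Phi(Y(Q)).
\]
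Hence the continuous function $Y(u(t))$ never equals $Y(Q)$. It starts
below $Y(Q)$, so it remains below. Since the mass is conserved, this
bounds $\|D^{\alpha/2}u(t)\|_{L^2}$ and completes the proof of Theorem
\ref{global}.

\end{document}
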